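\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\medskip\noindent\underline{\emph{Step #1}}\ \ #2\par\smallskip}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
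\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Reconnection of antiparallel vortex tubes]{Cut and connect: reconnection of antiparallel vortex tubes of arbitrary circulation for the Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that thin antiparallel vortex tubes reconnect under the Navier--Stokes equations on $\R^3$, whatever the ratio of their circulation to the viscosity. The initial vorticity is a mollified filament of arbitrary shape in which oppositely oriented strands almost touch. No other vorticity and no force are present. We show that the solution remains smooth while the tubes are cut and rejoined, that almost all the circulation passes to vortex lines following the reconnected link, and that the transfer is governed by a planar vortex dipole. For symmetric contacts we determine the knot type of the new lines, and we prove that helicity is conserved in the thin tube limit. As an application, any link can be turned into any other, keeping almost all its circulation, by a global smooth solution of finite energy.
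\end{abstract}

\maketitle

\section{Introduction}

A viscous incompressible fluid filling $\R^3$ is governed by the Navier--Stokes equations
\begin{equation}\label{NS}\tag{NS}
\partial_t u+(u\cdot\nabla)u+\nabla p=\nu\Delta u,\qquad \dive u=0,\qquad u(0,\cdot)=u_0,
\end{equation}
with $\nu>0$. The vorticity $\omega=\curl u$ solves
\begin{equation}\label{VNS}\tag{V-NS}
\partial_t\omega+(u\cdot\nabla)\omega=(\omega\cdot\nabla)u+\nu\Delta\omega,\qquad u=K*\omega,
\end{equation}
where $K$ is the Biot--Savart kernel. The integral curves of $\omega(t,\cdot)$ are the \emph{vortex lines}. In a smooth inviscid flow they move with the fluid, so a vortex tube keeps its knot type and its circulation $\Gamma$. Viscosity destroys both conservation laws. We prove that the best known instance of this, the reconnection of two antiparallel tubes, takes place for solutions of \eqref{NS} at every Reynolds number $\mathrm{Re}=\Gamma/\nu$.

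\subsection{Vortex reconnection}
The picture that emerges from experiments and simulations is as follows. Two tubes meet with opposite orientations, and their vorticities cancel in the contact zone. At both ends of this zone \emph{bridges} form, which carry the circulation from one tube to the other. In this way two rings merge \cite{KTH} and knots untie \cite{KI}. Melander and Hussain \cite{MH} called the process \emph{cut-and-connect}; see the surveys \cite{KT,YH}.

The first proof that the vortex lines of a smooth solution can change topology was given on the torus by Enciso, Luc\`a and Peralta-Salas \cite{ELP}. Ciampa and Luc\`a \cite{CL} found small solutions of finite energy on $\R^3$ whose vorticity has no zeros initially and has a hyperbolic zero later. In both constructions the datum is a sum of fields with very different frequencies. The new topology is that of a weak summand, uncovered after the strong one has decayed, and no circulation is followed from the old structure to the new one.

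Thin tubes have been studied separately. Vortex filaments of small circulation are covered by \cite{GM}. For arbitrary circulation, Bedrossian, Germain and Harrop-Griffiths \cite{BGH} proved short time existence for a curve without self-intersections; see \cite{FIV} for the motion of viscous filaments. Collisions are known in an asymptotic model \cite{BFM}, and reconnection is known for quantum vortices \cite{EP}. To our knowledge, cut-and-connect has not been proved for \eqref{NS}.

Our data are of the kind used in simulations. Fix a radial, radially nonincreasing $\rho\in C_c^\infty(B(0,1))$ with $\int\rho=1$. A \emph{filament} $\cC$ is a finite union of oriented, piecewise smooth closed curves, with unit tangent $\tau$ and length measure $\ell$. The tube of radius $\delta$ and circulation $\Gamma$ around $\cC$ is
\begin{equation}\label{datum}
\omega_0(x)=\Gamma\int_{\cC}\delta^{-3}\rho\Big(\frac{x-x'}{\delta}\Big)\tau(x')\de\ell(x').
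\end{equation}
The velocity $u_0=K*\omega_0$ belongs to $H^k(\R^3)$ for all $k$.

Let $\cC_0$ be a smoothly immersed filament whose only self-intersections are finitely many double points, the \emph{contacts}. We assume that at each of them the two tangents are opposite and the two curvature vectors $\kappa^\pm$ are different. Let $\cC_\delta$ be smooth filaments converging to $\cC_0$ in $C^2$ as $\delta\to0$. Centre Cartesian coordinates $x=(y,x_3)$ at a contact, with the $x_3$-axis tangent to $\cC_0$. Nearby, $\cC_\delta$ consists of an upward graph $y=f^+_\delta(x_3)$ and a downward graph $y=f^-_\delta(x_3)$. We assume that
\begin{equation}\label{contact}
\delta^{-1}f_\delta^\pm(\sqrt\delta\,z)\to F^\pm(z)\ \text{ in }C^2_{\rm loc}(\R),\qquad |F^+-F^-|>2.
\end{equation}
Thus $F^\pm$ are quadratic polynomials with second derivatives $\kappa^\pm$. For small $\delta$ the tubes are disjoint, and the gap between them can be any multiple of their radius.

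A contact is \emph{symmetric} if $F^+-F^-$ has constant direction. This happens, for instance, when the two strands are pushed apart in the direction $\kappa^+-\kappa^-$. No symmetry of the whole filament is implied.

The \emph{reconnected link} $\cC^\sharp$ is obtained from $\cC_0$ as follows. At each contact we delete both strands for $|x_3|<r$, with $r$ small. We then join the two lower endpoints by a segment, and likewise the two upper ones.

At positive times the vorticity is spread over the whole space, and its lines need not be closed. We therefore close them by short segments, as in \cite{Ar}, and measure sets of lines by their flux.

\begin{defn}\label{def:link}
Let $L$ be an oriented link and $\Gamma,\eta>0$. A smooth divergence-free field $\omega\in L^1(\R^3)$ is an \emph{$\eta$-vortex link of type $L$ and circulation $\Gamma$} if the following holds. There are disjoint solid tori $N_i$ whose cores form a link isotopic to $L$, flat round meridian discs $D_i$ of $N_i$ transverse to $\omega$, and Borel sets $G_i\subset D_i$, such that:
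\begin{enumerate}[(a)]
\item the fluxes of $\omega$ through $D_i$ and through $G_i$ differ from $\Gamma$ by at most $\eta\Gamma$;
\item the vortex line from any point of $G_i$ stays in $N_i$ until it returns to $D_i$, and this arc, closed by a segment of $D_i$, is isotopic in $N_i$ to the oriented core;
\item the union $U$ of these arcs satisfies $\int_U|\omega|\ge(1-\eta)\int_{\R^3}|\omega|$.
\end{enumerate}
If (b) holds with homotopy in place of isotopy, we call $\omega$ a \emph{weak} $\eta$-vortex link.
\end{defn}

In the weak case the loops still have the number of components and the linking numbers of $L$.

Put $\bar\rho(y)=\int\rho(y,x_3)\de x_3$. For the $j$-th contact, let $\zeta_j$ solve the planar vorticity equation with unit viscosity and datum $\mathrm{Re}\,[\bar\rho(y-F^+(0))-\bar\rho(y-F^-(0))]$, and set
\[
\Phi_j(\theta)=\frac{\|\zeta_j(\theta)\|_{L^1(\R^2)}}{2\,\mathrm{Re}}.
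\]
This function is nonincreasing, $\Phi_j(0)=1$, and $\Phi_j(\theta)\to0$ as $\theta\to\infty$ by \cite{GW}. Let $\Pi_j$ be the part of a small fixed disc $\{x_3=0,\ |y|<r\}$ that is closer to $\delta F^+(0)$ than to $\delta F^-(0)$. It cuts the upward tube at the contact. Our main result is the following.

\begin{mainthm}\label{T1}
Let $\nu,\Gamma,\theta>0$, let $\cC_\delta$ be as above, and let $\eta>2\sum_j\Phi_j(\theta)$. For all sufficiently small $\delta$, the solution of \eqref{NS} with initial vorticity \eqref{datum}, $\cC=\cC_\delta$, is smooth up to the time $T=\theta\delta^2/\nu$. Moreover:
\begin{enumerate}[(i)]
\item the flux of $\omega(t)$ through $\Pi_j$ is $\Gamma\Phi_j(\nu t/\delta^2)+o(1)$ as $\delta\to0$, uniformly on $[0,T]$;
\item $\omega(T)$ is a weak $\eta$-vortex link of type $\cC^\sharp$ and circulation $\Gamma$, and the tori $N_i$ lie within distance $O(\delta)$ of $\cC_\delta$;
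\item if all contacts are symmetric, then $\omega(T)$ is an $\eta$-vortex link of type $\cC^\sharp$.
\end{enumerate}
\end{mainthm}

Every $\eta>0$ is reached by taking $\theta$ large. Part (i) gives the circulation through a cross-section of the contact zone, which is the usual numerical diagnostic \cite{MH,YH}. For mirror-image tubes, as in the colliding rings of \cite{KTH}, the new lines are exactly closed.

\begin{cor}\label{cor}
Let $\mathcal K$ be a smooth knot in $\{x_1\ge0\}$ that meets the plane $\{x_1=0\}$ at a single point, with a nondegenerate tangency. Let $\mathcal K'$ be its mirror image with reversed orientation. Obtain $\cC_\delta$ by moving them apart by $\pm d\delta\,\ee_1/2$, with $d>2$. Then the arcs given by Theorem \ref{T1} are closed vortex lines of knot type $\mathcal K\#\mathcal K'$. In particular, two circular vortex rings of any circulation, inclined at any angle, merge into one ring.
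\end{cor}

\subsection{Helicity and global smooth solutions}
The helicity $H=\int u\cdot\omega$ has natural size $\Gamma^2$, and reconnection changes the linking numbers that contribute to it. Nevertheless, experiments indicate that it can survive reconnection \cite{S+}, and a geometric argument for idealized antiparallel tubes is given in \cite{LRS}. We derive this from the equations.

\begin{mainthm}\label{T2}
In Theorem \ref{T1}, suppose that all contacts are symmetric. Then
\[
\lim_{\delta\to0}\ \sup_{0\le t\le T}|H(t)-H(0)|=0.
\]
\end{mainthm}

The data of Theorem \ref{T1} are large. Near an isolated strand they are close to a straight vortex, so $\|u_0\|_{\dot B^{-1}_{\infty,\infty}}\gtrsim\Gamma$. For general shapes we do not know whether the solution stays smooth forever. For elongated filaments it does, and this puts no restriction on the topology.

\begin{mainthm}\label{T3}
Let $L_0,L_1$ be nonempty oriented links and $\nu,\Gamma,\eta>0$. There are a filament $\cC$ isotopic to $L_0$ and times $0<t_0<t_1$ with the following properties. The solution with initial vorticity \eqref{datum}, $\delta=1$, is global and smooth. For $k=0,1$, the field $\omega(t_k)$ is an $\eta$-vortex link of type $L_k$ and circulation $\Gamma$.
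\end{mainthm}

The proofs rest on three facts.
\begin{enumerate}[$i)$]
\item At the scale of the core the flow is close to a planar one, which is smooth at any Reynolds number. This gives the lifespan, but it does not determine the vortex lines. The tube is $1/\delta$ radii long, and the bridges are made by the small transverse part of $\omega$.
\item The transverse part is bounded pointwise, with no loss, by a geometric quantity that we call the \emph{tilt}. Its integral along the filament stays bounded as $\delta\to0$. Hence little flux leaks through the sides of the tubes.
\item In a contact zone the transverse part has size $\sqrt\delta$, and the rescaled vorticity converges to a divergence-free field built from a family of dipoles. The flux cannot cross the zone, so it must turn back. At a symmetric contact the limit field is reversible, and this prevents the bridges from being knotted.
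\end{enumerate}

Approximation by a slowly varying family of planar flows comes from Chemin and Gallagher \cite{CG}. Blow-up limits of bounded solutions are used as in \cite{KNSS,GMi}, and the tilt is reminiscent of the coherence condition of \cite{CF}. A linear system for the transverse vorticity also appears in \cite{BGH}. A heuristic, nearly planar model of reconnection was proposed by Saffman \cite{Sa}.

\begin{rem}
The threshold for $\delta$ depends on $\mathrm{Re}$, and $T$ is the viscous time of the gap. We do not treat the limit $\nu\to0$ at fixed $\delta$, the earlier phase in which distant tubes approach each other, or crossings at a fixed angle. At non-symmetric contacts we do not exclude local knots in the bridges.
\end{rem}

\subsection*{Organization of the paper}
Section 2 collects preliminaries, and Section 3 describes the geometry of the data. Section 4 contains the estimates on the solution. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections 5, 6 and 7. The Appendix contains the proofs of three elementary lemmas.

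\section{Notations and preliminaries}

We replace $u$ by $\delta\nu^{-1}u(\delta^2t/\nu,\delta x)$. From now on the viscosity and the core radius equal $1$, the circulation $\Gamma$ is the Reynolds number, and $T=\theta$. We write $\jb{x}=(1+|x|^2)^{1/2}$, and $a_h=(a_1,a_2)$ for the horizontal part of a vector. Constants $C,c>0$ may depend on $\Gamma$, $\rho$, $T$ and the limiting curve. They do not depend on the index $n$ of the sequences below.

\subsection{Some results on the Navier--Stokes equations}
Let $\PP$ be the Leray projector. We use the integral form
\begin{equation}\label{mild}
u=e^{t\Delta}u_0-\cB(u,u),\qquad \cB(a,b)(t)=\int_0^te^{(t-t')\Delta}\PP\dive(a\otimes b)(t')\de t'.
\end{equation}
The following facts are standard \cite{KNSS,LR}. The kernel of $e^{t\Delta}\PP\dive$ is bounded by $C(\sqrt t+|x|)^{-4}$. A solution with datum in $\bigcap_kH^k$ remains in this space as long as it is bounded. If $|u|\le M$ on $[0,T]$, then each $\|\nabla^ku\|_{L^\infty}$ is bounded there in terms of $M$, $T$ and $\|u_0\|_{C^k}$.

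\begin{lem}\label{L:weights}
Let $m$ be one of the weights $1$, $\jb{x}^{1/2}$, $\jb{\cdot}^{-3}*\lambda$, where $\lambda$ is a positive measure for which the convolution is finite. Suppose that $|a|,|b|\le M$ and $|w_0|,|f|\le m$ on $[0,T]\times\R^3$. Then the Neumann series for
\[
w=e^{t\Delta}w_0+f-\cB(a,w)-\cB(w,b)
\]
converges, and $|w|\le C(M,T)\,m$. For bounded data this is the only bounded solution. If $f=0$ and $a_n,b_n,w_{0,n}$ converge boundedly and locally uniformly, then so do the solutions.
\end{lem}

\begin{lem}\label{L:max}
Let $m>0$ satisfy $|\nabla m|+|\Delta m|\le Mm$. Let $\xi$ be a solution with polynomial growth of
\[
(\partial_t+u\cdot\nabla-\Delta)\xi=A\xi+f\quad\text{on }[0,T]\times\R^3,
\]
where $|u|,|A|\le M$ and $|\xi(0)|,|f|\le m$. Then $|\xi|\le C(M,T)\,m$. In particular, such solutions are unique.
\end{lem}

\subsection{Planar flows}\label{S:planar}
Let $\zeta_0\in L^1(\R^2)$ be bounded together with all its derivatives. The planar vorticity equation has a unique global solution $\zeta$ with this datum. Its $L^1$ and $L^\infty$ norms do not increase, and its velocity satisfies $\|v\|_{L^\infty}^2\le C\|\zeta\|_{L^1}\|\zeta\|_{L^\infty}$. The field $(v,0)$ is a bounded solution of \eqref{mild}, which we call a \emph{planar flow}. If $\zeta_0$ is radial, then $\zeta=e^{t\Delta}\zeta_0$. We need the following case of \cite[Theorem 1.2]{GW}.

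\begin{thm}\label{T:GW}
If $\zeta_0\in L^1(\R^2)$ has zero mean, then $\|\zeta(t)\|_{L^1}\to0$ as $t\to\infty$.
\end{thm}

By Lemma \ref{L:weights} and the implicit function theorem, $v$ depends smoothly on $\zeta_0\in C_c^\infty$ on bounded time intervals. By Lemma \ref{L:max}, $\zeta$ decays exponentially, locally uniformly in $\zeta_0$. In particular, $\|\zeta(t)\|_{L^1}$ depends continuously on $\zeta_0$.

\subsection{Flux of a family of lines}

\begin{lem}\label{L:flux}
Let $X$ be a $C^1$ divergence-free field near a compact, piecewise smooth domain $Q$. Suppose that $X$ points strictly inward on a smooth piece $E$ of $\partial Q$. Then almost every line starting on $E$ reaches $\partial Q$ again. The lines that first do so in a Borel set $\Sigma$ carry a flux of at most $\int_\Sigma|X\cdot\mathbf n|$.
\end{lem}

We also use that the passage map between two transverse surfaces is injective and preserves flux. An arc properly embedded in a ball is \emph{unknotted} if it bounds a disc together with an arc of the boundary. Two unknotted arcs with the same endpoints are isotopic relative to the boundary.

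\section{Construction of the initial data}

\subsection{Two types of filaments}
We work with sequences $\cC_n$ that depend on parameters $0<\sigma_n\le\delta_n\to0$. We often omit the index $n$.

\smallskip
\emph{Type I.} Here $\cC_n=\delta_n^{-1}\cC_{\delta_n}$ is the rescaled filament of Theorem \ref{T1}, and $\sigma_n=\delta_n$. All contacts are called \emph{active}.

\smallskip
\emph{Type II.} This type is needed only for Theorem \ref{T3}. A filament is \emph{upright} if it consists of finitely many smooth graphs $y=f(s)$ over compact intervals of the height $s$, and these are disjoint except at finitely many points $(y_0,s_0)$. Near each such point we require that it consist of two oppositely oriented arcs
\[
y=y_0\pm\tfrac12(s-s_0)^2\,\ee,\qquad \ee\in\mathbb S^1 .
\]
These are present either on both sides of $s_0$ (a \emph{contact}) or on one side only (a \emph{cusp}).

Fix an upright filament. We open each contact by adding $\pm\frac12d\delta\,\chi(s-s_0)\ee$ to its two arcs. Here $\chi\ge0$ is a fixed cut-off with small support, equal to $1$ near $0$, and $3\le d\le c_0/\delta$ with $c_0$ small. We then apply the map $(y,s)\mapsto(y/\delta,s/\sigma)$ and call the result $\cC(\delta,\sigma,d)$. A sequence of type II is $\cC_n=\cC(\delta_n,\sigma_n,d_n)$, where either $d_n$ is constant (the contacts are \emph{active}) or $d_n\to\infty$ (they are \emph{inactive}). Cusps are always active.

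\smallskip
A \emph{junction} is a contact or a cusp. In coordinates centred at a junction we put
\[
\e=\sigma/\sqrt\delta,\qquad s=\sigma x_3,\qquad z=\e x_3=s/\sqrt\delta.
\]
Note that $\e^2\le\sigma\le\e$. For $|s|$ less than a small fixed constant, the two \emph{branches} are graphs $y=F^\pm_n(z)$, where $+$ denotes the upward one. At an active junction $F_n^\pm\to F^\pm$ in $C^2_{\rm loc}$. In type II we have $F^\pm=\pm\frac12(z^2+d)\ee$, with $d=0$ at a cusp.

A \emph{fork} is a cusp, or one of the two sides of an active contact. After a half turn about a horizontal axis, we may assume that it lies in $z\le0$. A fork is \emph{symmetric} if $F^+-F^-$ has constant direction for $z<0$. Finally, $\cC_n(Z)$ denotes $\cC_n$ with the parts $|z|<Z$ of the branches at active junctions removed.

\subsection{The tilt}
For a unit vector $\ee$ we define
\begin{equation}\label{tilt}
\mu_n(x,\ee)=\int_{\cC_n}\frac{|\tau(x')\times\ee|}{\jb{x-x'}^3}\de\ell(x'),\qquad \mu_n(x)=\mu_n(x,\tau(x))\quad\text{for }x\in\cC_n.
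\end{equation}
We write $\mu_n^{>r}$ when the integral is restricted to $|x-x'|>r$. Clearly
\begin{equation}\label{peetre}
\mu_n(x+x',\ee)\le C\jb{x'}^3\mu_n(x,\ee),\qquad |\nabla^k\mu_n(\cdot,\ee)|\le C_k\,\mu_n(\cdot,\ee).
\end{equation}

\begin{lem}\label{L:geom}
Let $\cC_n$ be of type I or II.
\begin{enumerate}[(a)]
\item We have $\ell(\cC_n\cap B(x,r))\le Cr$ for all $x,r$, and $\ell(\cC_n)\simeq\sigma^{-1}$. Away from the tips of the cusps, the curvature is $O(\sigma)$.
\item On $\cC_n$ we have $\mu_n\le C\sigma+C\e\jb{z}^{-3}$, where the last term occurs only on the branches at a junction. Hence $\sup_{\cC_n}\mu_n\to0$ and $\int_{\cC_n}\mu_n\de\ell\le C$.
\item For every $r$ there is $Z$ such that, for large $n$ and all $x\in\cC_n(Z)$, the set $\cC_n\cap B(x,r)$ is a single smooth arc.
\item At a fork, let $z_n\to z_*<0$ and $x_n=(0,z_n/\e)$. Then, for every $r\ge0$,
\[
\mu_n^{>r}(x_n,\ee_3)\le C(z_*)\,\e\jb{r}^{-2}+o(\e).
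\]
\end{enumerate}
\end{lem}

\begin{proof}
The filament is a union of boundedly many graphs of bounded slope. In type II the slopes are $O(\sigma/\delta)$ and the second derivatives are $O(\sigma^2/\delta)$. This gives (a). A dyadic decomposition then yields
\begin{equation}\label{tail}
\int_{\cC_n\setminus B(x,r)}\jb{x-x'}^{-p}\de\ell(x')\le C\jb{r}^{1-p},\qquad p=2,3.
\end{equation}
On the branches at a junction, Taylor's formula and $\kappa^+\ne\kappa^-$ give
\begin{equation}\label{taylor}
|\tau\times\ee_3|\le C\e\jb{z},\qquad |F_n^+(z)-F_n^-(z)|\ge cz^2-C.
\end{equation}

Two points $x,x'\in\cC_n$, with tangents $\tau,\tau'$, are in one of three situations. We estimate the contribution of each to $\mu_n(x)$ by \eqref{tail}.
\begin{itemize}
\item They lie on the same graph. Then $|\tau\times\tau'|\le C\sigma|x-x'|$, which contributes $C\sigma$.
\item They are at distance at least $c/\delta$. Since always $|\tau\times\tau'|\le C\sigma/\delta$, this contributes $C\sigma\delta$.
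\item They lie on different branches at a junction. By \eqref{taylor}, $|\tau\times\tau'|\le C\e\jb{z}+C\e^2|x-x'|$ and $\jb{x-x'}\ge c\jb{z}^2$. This contributes $C\e\jb{z}^{-3}+C\sigma$.
\end{itemize}
Since $\de\ell\simeq\de z/\e$ on the branches, (b) follows.

Let $x\in\cC_n(Z)$. At an active junction, the other branch is at distance at least $cZ^2-C$ from $x$. At an inactive one it is at distance at least $c\min(d_n,1/\delta_n)$. All other strands are at distance at least $c/\delta$, and the tip of a cusp is at distance at least $Z/\e$. This proves (c).

In (d), the parts of the branches with $|z-z_*|\le|z_*|/2$ contribute $C\e\jb{r}^{-2}$, by \eqref{taylor}. The rest of the branches is at distance at least $c/\e$ and contributes $C\e^2$. The remaining strands contribute $C\sigma\delta=o(\e)$.
\end{proof}

\section{Approximation by planar flows}

In this section $\cC_n$ is any sequence of filaments such that
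\begin{equation}\label{H}
\ell(\cC_n\cap B(x,r))\le Cr\ \text{ for all }x,r,\qquad \sup_{\cC_n}\mu_n\to0.
\end{equation}
We denote by $u_n$ the solution with initial vorticity $\omega_n(0)=\Gamma\rho*(\tau\,\ell|_{\cC_n})$, and we fix $T>0$.

\begin{prop}\label{P:zero}
For large $n$ the solution $u_n$ is smooth on $[0,T]$, and $|\nabla^ku_n|\le C_k$ there. Given points $x_n$, a subsequence of $u_n(t,x_n+\cdot)$ converges to a planar flow, in suitable Cartesian coordinates. The convergence is locally uniform on $[0,T]\times\R^3$, with all spatial derivatives. The initial vorticity of the planar flow is the limit of $\omega_n(0,x_n+\cdot)$.
\end{prop}

\begin{proof}
The kernel $K*\rho$ and its derivatives are $O(\jb{x}^{-2})$. By \eqref{tail}, which uses only \eqref{H}, the data are bounded in every $C^k$. So a subsequence of $\omega_n(0,x_n+\cdot)$ converges locally uniformly to some field $\omega_\infty$.

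If $\dist(x_n,\cC_n)\to\infty$, then $\omega_\infty=0$. Otherwise, choose $x_n'\in\cC_n$ at bounded distance from $x_n$, with $\tau(x_n')\to\ee_3$ say. By \eqref{peetre},
\[
|\omega_n(0,x)\times\tau(x_n')|\le C\mu_n(x,\tau(x_n'))\le C\jb{x-x_n'}^3\mu_n(x_n'),
\]
so $\omega_\infty$ is parallel to $\ee_3$. Being divergence-free, it has the form $\zeta_0(y)\ee_3$.

The bound $\int_{B(x,r)}|\omega_n(0)|\le Cr$ has two consequences. First, $\|\zeta_0\|_{L^1}+\|\zeta_0\|_{L^\infty}\le C$. Second, the tails of the Biot--Savart integral are uniformly small, so $u_n(0,x_n+\cdot)$ converges locally uniformly to the velocity of $\zeta_0$. By Section \ref{S:planar}, all the planar flows obtained in this way are bounded for all times by one constant $M$. We take $M$ to bound the data $u_n(0)$ as well.

Let $v$ be the planar flow and $w_n=u_n(t,x_n+\cdot)-v$. Then
\[
w_n=e^{t\Delta}w_n(0)-\cB(u_n(\cdot,x_n+\cdot),w_n)-\cB(w_n,v),\qquad |w_n(0)|\le o(1)\jb{x}^{1/2}.
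\]
By Lemma \ref{L:weights}, $|w_n|\le o(1)\jb{x}^{1/2}$ on any interval $[0,t_n]\subset[0,T]$ on which $|u_n|\le M+1$.

Suppose that, for infinitely many $n$, $|u_n|$ first reaches $M+1$ at a time $t_n\le T$ and a point $x_n$. With these points we get $M+1\le|v(t_n,0)|+o(1)\le M+o(1)$, a contradiction. Hence $|u_n|\le M+1$ on $[0,T]$ for large $n$. The derivative bounds follow, and the derivatives converge by interpolation.
\end{proof}

The next estimate is the key to following vortex lines along the whole tube. Put $W_n(x)=e^{-\dist(x,\cC_n)}$.

\begin{prop}\label{P:tilt}
For $0<t\le T$ and every unit vector $\ee$, with $C$ independent of $\ee$,
\begin{gather*}
|\omega_n|\le CW_n,\qquad |\partial_\ee u_n|\le C\mu_n(\cdot,\ee),\\
|\omega_n\times\ee|\le C\mu_n(\cdot,\ee)W_n,\qquad |\nabla(\omega_n\times\ee)|\le Ct^{-1/2}\mu_n(\cdot,\ee).
\end{gather*}
\end{prop}

\begin{proof}
We take $\ee=\ee_3$ and omit $n$. The weight $\widetilde W=\exp(-\rho*\dist(\cdot,\cC))$ is comparable to $W$ and is admissible in Lemma \ref{L:max}. Applying that lemma to \eqref{VNS} gives the first bound.

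Since $\dive\omega=0$, we have $\partial_3\omega=\curl(\omega\times\ee_3)$. Therefore
\begin{equation}\label{w0}
\partial_3u(0)=\PP(\omega(0)\times\ee_3)=\Gamma(\PP\rho)*(\tau\times\ee_3\ \ell|_{\cC}).
\end{equation}
The matrix kernel $\PP\rho$ is $O(\jb{x}^{-3})$, so $|\partial_3u(0)|\le C\mu(\cdot,\ee_3)$. The field $w=\partial_3u$ solves
\[
w=e^{t\Delta}w(0)-\cB(u,w)-\cB(w,u).
\]
Lemma \ref{L:weights} with the weight $\mu(\cdot,\ee_3)$ gives the second bound.

The horizontal vorticity solves
\begin{equation}\label{horiz}
(\partial_t+u\cdot\nabla-\Delta)\omega_h=(\omega_h\cdot\nabla_y)u_h+\omega_3\,\partial_3u_h.
\end{equation}
Its datum and the last term are bounded by $C\mu(\cdot,\ee_3)\widetilde W$. By \eqref{peetre} this weight is admissible in Lemma \ref{L:max}, which gives the third bound. The fourth is the interior gradient estimate for \eqref{horiz}, on parabolic cylinders of radius $\frac12\min(1,\sqrt t)$.
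\end{proof}

We now identify the leading term of the horizontal vorticity.

\begin{prop}\label{P:first}
Choose Cartesian coordinates, depending on $n$, in which $u_n$ converges to a planar flow $v$ with vorticity $\zeta\ee_3$. Let $\lambda_n>0$. Suppose that the measures $\fm_n=\lambda_n^{-1}\tau_h\,\ell|_{\cC_n}$ converge locally weakly to $\fm$, and that
\begin{equation}\label{tight}
\mu_n(0,\ee_3)\le C\lambda_n,\qquad \lim_{r\to\infty}\limsup_{n\to\infty}\lambda_n^{-1}\mu_n^{>r}(0,\ee_3)=0.
\end{equation}
Let $w$ be the solution, given by Lemma \ref{L:weights}, of
\[
w=e^{t\Delta}w_0-\cB(v,w)-\cB(w,v),\qquad w_0=\Gamma(\PP\rho)*(\fm\times\ee_3).
\]
Let $\Xi$ be the solution with polynomial growth of
\begin{equation}\label{Xi}
(\partial_t+v\cdot\nabla-\Delta)\Xi=(\Xi\cdot\nabla_y)v+\zeta w_h,\qquad \Xi(0)=\Gamma\rho*\fm.
\end{equation}
Then $\lambda_n^{-1}\omega_{n,h}\to\Xi$ locally uniformly on $[0,T]\times\R^3$, and in $C^1_{\rm loc}(\R^3)$ for each $t>0$.
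\end{prop}

\begin{proof}
Let $w_n=\lambda_n^{-1}\partial_3u_n$. By \eqref{w0}, it solves the equation linearized at $u_n$ with datum $\Gamma(\PP\rho)*(\fm_n\times\ee_3)$. Split $\fm_n=\fm_n'+\fm_n''$ with a continuous cut-off that equals $1$ on $B(0,r)$ and is supported in $B(0,2r)$. Split $\fm$, $w_n$ and $w$ accordingly.

The data of $w_n'$ converge uniformly, so $w_n'\to w'$ locally uniformly by Lemma \ref{L:weights}. The same lemma gives
\[
|w_n''|\le C\jb{\cdot}^{-3}*|\fm_n''|\le C\jb{x}^3\lambda_n^{-1}\mu_n^{>r}(0,\ee_3),
\]
and $|w''|$ is bounded by the upper limit of the right-hand side. Letting $n\to\infty$ and then $r\to\infty$, we obtain $w_n\to w$ locally uniformly.

By Proposition \ref{P:tilt}, $|\lambda_n^{-1}\omega_{n,h}|+|w_n|\le C\jb{x}^3$. The data $\Gamma\rho*\fm_n$ converge in $C^\infty_{\rm loc}$. Local parabolic estimates for \eqref{horiz} therefore give compactness in the stated topologies. Every limit solves \eqref{Xi}, and the solution is unique by Lemma \ref{L:max}.
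\end{proof}

\section{Vortex reconnection}

Let $\cC_n$ be of type I or II. By Lemma \ref{L:geom}, it satisfies \eqref{H}.

\subsection{The bridges}
Fix a fork. For $z\le0$, let $v(t,y,z)$ and $\zeta(t,y,z)$ be the planar flow with
\[
\zeta(0,y,z)=\Gamma\big[\bar\rho(y-F^+(z))-\bar\rho(y-F^-(z))\big].
\]
Let $\Xi(t,y,z)\in\R^2$ solve
\begin{equation}\label{bridge}
\begin{cases}
(\partial_t+v\cdot\nabla_y-\Delta_y)\Xi=(\Xi\cdot\nabla_y)v+\zeta\,\partial_zv,\\
\Xi(0)=\Gamma\big[(F^+)'\bar\rho(y-F^+)-(F^-)'\bar\rho(y-F^-)\big].
\end{cases}
\end{equation}
The field $\Omega=(\Xi,\zeta)$ is smooth. By Lemma \ref{L:max} it decays exponentially in $y$, locally uniformly in $z$. We compare it with
\[
\Omega_n(t,y,z)=(\e^{-1}\omega_{n,h},\ \omega_{n,3})(t,y,z/\e).
\]
The field $\Omega_n$ is divergence-free in $(y,z)$, and its integral curves are the vortex lines of $\omega_n$ written in these coordinates. Fluxes through horizontal surfaces are the same for $\Omega_n$ and $\omega_n$.

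\begin{lem}\label{L:bridge}
We have $\Omega_n\to\Omega$ locally uniformly on $[0,T]\times\R^2\times(-\infty,0)$. In particular, $\Omega$ is divergence-free.
\end{lem}

\begin{proof}
Let $z_n\to z_*<0$ and move the origin to $(0,z_n/\e)$. The filaments converge to the two vertical lines $y=F^\pm(z_*)$, so $u_n\to v(\cdot,\cdot,z_*)$ by Proposition \ref{P:zero}.

We apply Proposition \ref{P:first} with $\lambda_n=\e$. Condition \eqref{tight} is Lemma \ref{L:geom}(d). The measure $\fm$ has constant density $\pm(F^\pm)'(z_*)$ on the two lines, so $\Gamma\rho*\fm$ is the datum $\Xi(0)$ in \eqref{bridge}.

The field $w_0$ is independent of $x_3$, is divergence-free and vanishes as $|y|\to\infty$. Moreover
\[
\curl w_0=\curl(\Xi(0)\times\ee_3)=-(\dive_y\Xi(0))\,\ee_3=\partial_z\zeta(0)\,\ee_3.
\]
Hence $w_0=\partial_zv(0)$, and $w=\partial_zv$ by uniqueness of bounded solutions. So \eqref{Xi} reduces to \eqref{bridge}. Since the sequence $z_n$ was arbitrary, the convergence is locally uniform in $z$.
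\end{proof}

\begin{lem}\label{L:sym}
Suppose that the fork is symmetric. Rotate the $y$-plane so that $F^+-F^-=q(z)\ee_1$ with $q>0$ for $z<0$, and put $F=(F^++F^-)/2$. In the coordinates $(y-F(z),z)$ the field $\Omega$ becomes
\[
\widetilde\Omega(t,y,z)=(\Xi-F'\zeta,\ \zeta)(t,y+F(z),z).
\]
Let $\cS$ be the reflection $y_1\mapsto-y_1$. Then $\widetilde\Omega\circ\cS=-\cS\widetilde\Omega$. Moreover, $\widetilde\Omega_3>0$ for $y_1>0$, $z<0$ and $t>0$.
\end{lem}

\begin{proof}
The change of coordinates replaces $\partial_zv$ by $\partial_zv+(F'\cdot\nabla_y)v$. On the other hand,
\[
(\partial_t+v\cdot\nabla_y-\Delta_y)(F'\zeta)-(F'\zeta\cdot\nabla_y)v=-\zeta\,(F'\cdot\nabla_y)v.
\]
So $\widetilde\Omega$ solves the same equations as $\Omega$, with $F^\pm$ replaced by $\pm q\ee_1/2$. These equations and data are invariant under
\[
(v,\Xi,\zeta)\mapsto(\cS v\circ\cS,\ -\cS\Xi\circ\cS,\ -\zeta\circ\cS),
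\]
and the symmetry follows by uniqueness.

Thus $\widetilde\Omega_3$ vanishes on $y_1=0$. Its datum is nonnegative and not identically zero on $y_1>0$, because $\bar\rho$ is radially nonincreasing. The strong maximum principle gives the positivity.
\end{proof}

A field with $X\circ\cS=-\cS X$ is \emph{reversible}. If one of its integral curves $\gamma$ meets the mirror plane at the parameter $a_1$, then
\begin{equation}\label{rev}
\gamma(a_1+a)=\cS\gamma(a_1-a),
\end{equation}
since both sides solve the same initial value problem.

\subsection{Following the vortex lines}
To each fork we attach the number
\[
\phi=\frac1{2\Gamma}\|\zeta(T,\cdot,0)\|_{L^1}.
\]
It is zero for a cusp. For both forks of the $j$-th contact in Theorem \ref{T1} it equals $\Phi_j(T)$.

\begin{prop}\label{P:main}
Let $\eta>\sum\phi$, where the sum runs over all forks. Let $L$ be the link obtained by reconnecting $\cC_n$ at its active contacts. For large $n$, the field $\omega_n(T)$ is a weak $\eta$-vortex link of type $L$ and circulation $\Gamma$, with tori at bounded distance from $\cC_n$. If all forks are symmetric, it is an $\eta$-vortex link.
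\end{prop}

\begin{proof}
All fields are evaluated at time $T$. Let $\alpha>0$ be small. Let $g=e^{T\Delta}\bar\rho$, a positive radial function on $\R^2$ with integral $1$. We choose in turn a radius $R$, a length $Z$, a box at each fork, and finally $n$.

The radius $R$ is so large that
\begin{equation}\label{R}
\int_{|y|>R}g\le\alpha,\qquad C_*\jb{R}^4e^{-R}\le\alpha\Gamma.
\end{equation}
Here $C_*$ is a large constant, determined by the constants in Lemma \ref{L:geom}(a),(b) and Proposition \ref{P:tilt}. It does not depend on $R$, $Z$ or $n$.

\step{1}{The tubes.}
We claim that there is $Z$ with the following property for large $n$. For every $x\in\cC_n(Z-1)$ and every $x'$ in the normal disc of radius $R$ at $x$,
\begin{equation}\label{core}
|\omega_n(x')-\Gamma g(|x'-x|)\tau(x)|\le\alpha\Gamma g(|x'-x|).
\end{equation}
If not, there are $Z_k\to\infty$, indices $n_k$ as large as we please, and points $x_k\in\cC_{n_k}(Z_k-1)$ at which \eqref{core} fails. By Lemma \ref{L:geom}(a),(c), the filaments seen from $x_k$ converge, along a subsequence, to a single straight line. By Proposition \ref{P:zero}, the vorticities converge to the radial planar solution $\Gamma g$ around it. This is a contradiction, since $g$ has a positive minimum on $|y|\le R$.

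We also take $Z$ so large that Lemma \ref{L:geom}(c) holds on $\cC_n(Z-1)$ with $r=4R$. The normal discs then form disjoint embedded tubes. At each fork we truncate them by the plane $z=-Z$. The two end faces $E_n^\pm$ converge to the discs
\[
E^\pm=\{|y-F^\pm(-Z)|\le R,\ z=-Z\}.
\]
By \eqref{core}, $\pm\zeta>0$ on $E^\pm$, and the flux through any normal disc lies between $(1-2\alpha)\Gamma$ and $(1+\alpha)\Gamma$.

The arclength coordinate of a tube has gradient $(1+o(1))\tau$. By \eqref{core}, it increases along vortex lines at a rate bounded below. Hence a line that enters a tube either meets its lateral boundary, or runs through it as a graph over the axis. In the second case it is an unknotted arc in the tube.

Let $x'$ be a point of the lateral boundary, in the normal disc at $x$. The normal $\mathbf n$ at $x'$ is orthogonal to $\tau(x)$, and $\dist(x',\cC_n)=R$. By Proposition \ref{P:tilt} and \eqref{peetre},
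\[
|\omega_n\cdot\mathbf n|(x')\le|\omega_n(x')\times\tau(x)|\le C\jb{R}^3e^{-R}\mu_n(x).
\]
By Lemma \ref{L:flux} and Lemma \ref{L:geom}(b), the total flux lost through the sides of all the tubes is at most
\begin{equation}\label{leak}
C\jb{R}^4e^{-R}\int_{\cC_n}\mu_n\de\ell\le\alpha\Gamma.
\end{equation}

\step{2}{The boxes.}
Fix a fork. The function $\zeta(\cdot,z)$ has zero mean, and its $L^1$ norm is continuous in $z$. So there is $z_1\in(-Z,0)$ such that
\[
\int\max(\zeta(y,z_1),0)\de y\le(\phi+\alpha)\Gamma.
\]
Let $Q=\{|y|\le R',\ -Z\le z\le z_1\}$. We take $R'$ so large that $Q$ contains both branches between these heights, that $E^\pm$ lie in the interior of its bottom face, and that $\int|\Omega\cdot\mathbf n|\le\alpha\Gamma$ over its side.

Passing to the limit in $|\omega_n|\le CW_n$ gives
\[
|\zeta(y,-Z)|\le C\sum_\pm e^{-|y-F^\pm(-Z)|}.
\]
By \eqref{R}, the integral of $|\zeta|$ over the bottom face outside $E^+\cup E^-$ is at most $\alpha\Gamma$.

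We apply Lemma \ref{L:flux} to the lines of $\Omega$ that enter $Q$ through $E^+$. They cannot leave through $E^+$, and they can reach the top only where $\zeta\ge0$. Hence all of them, except for a flux $(\phi+3\alpha)\Gamma$, first return to $\partial Q$ in the interior of $E^-$. Among the starting points of these lines we choose a compact set $G$ in the interior of $E^+$, such that $E^+\setminus G$ has flux at most $(\phi+4\alpha)\Gamma$.

Suppose that the fork is symmetric, and let $\gamma$ be one of these arcs. We use the coordinates of Lemma \ref{L:sym}. The signs of $\zeta$ on $E^\pm$ show that $\gamma$ starts in $y_1>0$ and ends in $y_1<0$. Let $a_1$ be the first parameter at which $y_1=0$. On $[0,a_1]$ the height $z$ increases strictly. By \eqref{rev}, the arc then descends along its mirror image, and it reaches the bottom at the parameter $2a_1$. The horizontal segments joining $\gamma(a_1-a)$ to $\gamma(a_1+a)$ are disjoint, and they lie in $Q$ because its horizontal sections are convex. They sweep out a disc bounded by $\gamma$ and a segment of the bottom face. So $\gamma$ is unknotted in $Q$.

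We return to a general fork. By Lemma \ref{L:bridge} and Gronwall's inequality, the lines of $\Omega_n$ starting in $G$ converge in $C^1$ to those of $\Omega$, uniformly on $G$. The latter are transverse to $\partial Q$ at both ends and lie in the interior of $Q$ in between. So for large $n$ every vortex line from $G\subset E_n^+$ stays in $Q$ until it leaves through $E_n^-$. If the fork is symmetric, it is unknotted in $Q$. The flux through $E_n^+\setminus G$ is at most $(\phi+5\alpha)\Gamma$.

\step{3}{The reconnected link.}
For large $n$ the boxes are mutually disjoint, and each meets the tubes only along its two faces $E_n^\pm$. So the tubes and boxes form disjoint solid tori $N_i$. Each torus is a closed tube, or a cyclic chain of balls glued along discs. Its core follows the axes of the tubes and crosses each box along an unknotted arc. At a contact this is exactly the reconnection, and at a cusp it does not change the link. Hence the cores form a link isotopic to $L$.

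Let $D_i$ be a normal disc of a tube in $N_i$. Let $G_i\subset D_i$ consist of the points whose line goes once around $N_i$, avoiding the sides of the tubes and entering each box through its set $G$. The passage maps are injective and preserve flux, so the losses of Steps 1 and 2 add up. The flux through $G_i$ is therefore at least
\begin{equation}\label{good}
\Big(1-\sum\phi-C\alpha\Big)\Gamma,
\end{equation}
where $C$ depends only on the number of forks.

Each of these lines crosses the balls of the chain once and in order, so its loop is homotopic to the core. If all forks are symmetric, the line is unknotted in every ball, so its loop is isotopic to the core. For small $\alpha$ this proves (a) and (b) in Definition \ref{def:link}.

\step{4}{The mass of the vorticity.}
The part of $\cC_n$ outside the tubes has length $O(Z/\e)=o(\ell(\cC_n))$. The integral of $|\omega_n|$ over the union $U$ of the arcs equals the integral of their length with respect to flux. By \eqref{good},
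\[
\int_U|\omega_n|\ge\Big(1-\sum\phi-C\alpha-o(1)\Big)\Gamma\,\ell(\cC_n).
\]

We now bound the total mass. By \eqref{core}, the tubes contribute at most $(1+\alpha+o(1))\Gamma\ell(\cC_n)$. The other points within distance $R$ of $\cC_n$ contribute $o(\ell(\cC_n))$. The $r$-neighbourhood of $\cC_n$ has volume at most $C\jb{r}^3\ell(\cC_n)$. So, by $|\omega_n|\le CW_n$, the points at distance more than $R$ contribute at most
\[
C\jb{R}^3e^{-R}\ell(\cC_n)\le\alpha\Gamma\ell(\cC_n).
\]
For small $\alpha$ and large $n$ this proves (c).
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
It suffices to argue along an arbitrary sequence $\delta_n\to0$, which gives a sequence of type I. Smoothness follows from Proposition \ref{P:zero}. Each contact has two forks, so (ii) and (iii) follow from Proposition \ref{P:main}.

For (i), place the origin at the $j$-th contact. By Proposition \ref{P:zero}, $\omega_{n,3}\to\zeta_j$ locally uniformly on $[0,T]\times\R^3$. On the rescaled set $\Pi_j$ we have $\dist(x,\cC_n)\ge c|y|-C$, so Proposition \ref{P:tilt} controls the tails. The flux thus converges, uniformly in $t$, to the integral of $\zeta_j$ over a half-plane. As in Lemma \ref{L:sym}, $\zeta_j$ is nonnegative on this half-plane and odd with respect to its boundary. The integral is therefore $\frac12\|\zeta_j\|_{L^1}=\Gamma\Phi_j$. \qed

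\begin{proof}[Proof of Corollary \ref{cor}]
The contact is symmetric, and $\cC^\sharp=\mathcal K\#\mathcal K'$. Let $\cS$ be the reflection in $\{x_1=0\}$. We have $\omega\circ\cS=-\cS\omega$ at time $0$, and hence at all times by uniqueness.

Take the disc $D$ in the tube around $\mathcal K$, so that $\cS D$ is a normal disc of the other tube. Let $\gamma$ be one of the arcs, starting at $p\in D$. It crosses $\cS D$ exactly once. It meets the mirror plane on its way there, and by \eqref{rev} the crossing point is $\cS p$. It meets the plane again on its way back to $D$. By \eqref{rev} at this second meeting, its next intersection with $D$ is $\cS\cS p=p$.
\end{proof}

\section{Conservation of helicity}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\cC_n$ be of type I, with symmetric contacts. The helicity satisfies
\[
H_n'=-2\int\fh_n\de x,\qquad \fh_n=\omega_n\cdot\curl\omega_n.
\]
In any positively oriented Cartesian frame,
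\begin{equation}\label{h}
\fh_n=\omega_{n,3}(\partial_1\omega_{n,2}-\partial_2\omega_{n,1})+\omega_{n,h}\cdot(\curl\omega_n)_h.
\end{equation}
Proposition \ref{P:tilt} therefore gives $|\fh_n|\le Ct^{-1/2}\mu_n(\cdot,\ee)W_n$ for every unit vector $\ee$.

We distribute $\fh_n$ along the filament. For $x'\in\cC_n$ put
\[
\psi_n(x,x')=\frac{e^{-|x-x'|}}{\int_{\cC_n}e^{-|x-x''|}\de\ell(x'')},\qquad \cH_n(x')=\int_{\R^3}\fh_n(x)\psi_n(x,x')\de x.
\]
Then $\int\fh_n\de x=\int_{\cC_n}\cH_n\de\ell$. The denominator of $\psi_n$ is at least $cW_n(x)$. Choosing $\ee=\tau(x')$ and using \eqref{peetre}, we get
\begin{equation}\label{dom}
|\fh_n(x)|\psi_n(x,x')\le Ct^{-1/2}\mu_n(x')\jb{x-x'}^3e^{-|x-x'|},\qquad |\cH_n|\le Ct^{-1/2}\mu_n.
\end{equation}
By Lemma \ref{L:geom}(b) and dominated convergence in $t$, it suffices to show that $\int\cH_n\de\ell\to0$ for each fixed $t>0$.

Whenever Proposition \ref{P:first} applies, \eqref{h} shows that $\lambda_n^{-1}\fh_n$ converges locally uniformly to
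\[
\fh_\infty=\zeta(\partial_1\Xi_2-\partial_2\Xi_1)+\Xi_1\partial_2\zeta-\Xi_2\partial_1\zeta.
\]
By \eqref{dom}, we may pass to the limit in the integral defining $\cH_n$. There are two cases.

\emph{Away from the contacts.} Fix a point of $\cC_0$ that is not a contact, with curvature vector $\kappa$. Let $x_n'\in\cC_n$ be the corresponding points. Take $x_n'$ as the origin and $\ee_3=\tau(x_n')$. As in Lemma \ref{L:geom},
\[
\mu_n^{>r}(0,\ee_3)\le C\delta\jb{r}^{-1}+O(\delta^2).
\]
So Proposition \ref{P:first} applies with $\lambda_n=\delta$, and $\fm$ has density $x_3\kappa$ on the vertical axis. This measure is odd in $x_3$. The planar flow is invariant under reflection in the plane $x_3=0$. Hence $w_h$, $\Xi$ and $\fh_\infty$ are odd in $x_3$. The limit of $\psi_n$ is even, so $\delta^{-1}\cH_n(x_n')\to0$.

\emph{At a contact.} Fix $z\ne0$, and let $x_n^\pm$ be the points of the two branches at this height. We take $\lambda_n=\e$, as in Lemma \ref{L:bridge}. The expression for $\fh_\infty$ does not change when $F'\zeta$ is subtracted from $\Xi$. By Lemma \ref{L:sym}, $\fh_\infty$ is thus odd with respect to the plane that bisects the two limiting lines. The limit of $\psi_n(\cdot,x_n^+)+\psi_n(\cdot,x_n^-)$ is even with respect to this plane. So $\e^{-1}(\cH_n(x_n^+)+\cH_n(x_n^-))\to0$.

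Finally, fix a large $Z$ and a small $r$, and split $\cC_n$ into three parts. On the parts $|z|\le Z$ of the branches we have $\de\ell=(1+o(1))\de z/\e$. Their contribution tends to zero by the second case and dominated convergence. By \eqref{dom} and Lemma \ref{L:geom}(b), the parts of the branches with $|z|>Z$ and $|s|\le r$ contribute at most $Ct^{-1/2}(Z^{-2}+r)$. On the rest of the filament, which has length $O(1/\delta)$, we have $\mu_n\le C(r)\delta$. Its contribution tends to zero by the first case and dominated convergence. Letting $Z\to\infty$ and $r\to0$ completes the proof.
\end{proof}

\section{Global smooth solutions}

\begin{proof}[Proof of Theorem \ref{T3}]
By scaling we may assume $\nu=1$.

\step{1}{Choice of the filament.}
Any two oriented links are related by finitely many orientation-preserving band moves (compare \cite{Ka}). Indeed, the oriented smoothing of a crossing is such a move, and smoothing all crossings gives an unlink. The components of an unlink can be merged by band moves, and every band move can be reversed.

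We claim that there is a filament with contacts that gives $L_0$ when they are all opened, and $L_1$ when they are all reconnected. We argue by induction on the number of moves. Suppose that such a filament exists for the pair $L',L_1$, and that $L_0$ is obtained from $L'$ by one band move. Draw $L'$ as the opened filament, with a short segment across each gap. By general position, we may take the band thin and disjoint from these segments. After the move, its two long sides are oppositely oriented, and we pinch them together at one point. Opening all contacts now gives $L_0$. Reconnecting the new contact undoes the move, and reconnecting the others then gives $L_1$. This proves the claim.

By an isotopy we put each contact in the standard vertical form, and make the height a Morse function on the filament. We then sharpen each extremum to a standard cusp. The result is upright. We use the filaments $\cC(\delta,\sigma,d)$ built from it. They are isotopic to $L_0$, and all their forks are symmetric.

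\step{2}{Choice of the parameters.}
Put $t_0=1$. There are $d$ and $\delta_0$ such that $\omega(t_0)$ is an $\eta$-vortex link of type $L_0$ and circulation $\Gamma$ whenever $\sigma\le\delta\le\delta_0$. Otherwise there would be a sequence of counterexamples with $\delta_n\to0$, $d_n\to\infty$ and $d_n\delta_n\le c_0$. Its contacts are inactive, so its only forks are cusps, for which $\phi=0$. This contradicts Proposition \ref{P:main}.

Fix this $d$, so that the contacts are active. By Theorem \ref{T:GW}, there is $t_1>1$ for which $\sum\phi<\eta$. Apply Proposition \ref{P:main} again, and decrease $\delta_0$ if necessary. Then $\omega(t_1)$ is an $\eta$-vortex link of type $L_1$ and circulation $\Gamma$ whenever $\sigma\le\delta\le\delta_0$. We fix $\delta=\delta_0$. The parameter $\sigma$ is still free.

\step{3}{Decay in each horizontal plane.}
Let $\sigma_n\to0$ and $\cC_n=\cC(\delta,\sigma_n,d)$. The slopes tend to zero, so \eqref{H} holds. The filaments lie in a fixed vertical cylinder.

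Seen from heights $x_3$ with $\sigma_nx_3\to s$, the initial vorticities converge to $\zeta(0,y,s)\ee_3$, where
\[
\zeta(0,y,s)=\Gamma\sum\pm\,\bar\rho(y-f(s)/\delta).
\]
The sum runs over the opened arcs at height $s$, and the signs are given by their orientations. This function has zero mean, because the filament is closed. It is continuous in $s$, because the two arcs at a cusp cancel there. It vanishes for large $|s|$.

For the corresponding planar flows, the norms $\|\zeta(t,\cdot,s)\|_{L^1}$ are continuous in $s$. By Theorem \ref{T:GW} they decrease to zero as $t\to\infty$, and by Dini's theorem the convergence is uniform in $s$.

Write $\|f\|_*=\sup_{x_3}\|f(\cdot,x_3)\|_{L^1(\R^2)}$, and let $c_*>0$ be a small absolute constant. Choose $T_*\ge t_1$ with $\sup_s\|\zeta(T_*,\cdot,s)\|_{L^1}<c_*$. By Proposition \ref{P:zero} and the bound $|\omega_n|\le CW_n$, for large $n$ the solution is smooth on $[0,T_*]$ and
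\[
\|\omega_n(T_*)\|_*<c_*.
\]
Fix such an $n$.

\step{4}{Global existence.}
The rest is a small data argument in the spirit of \cite{GM}. Restart the time at $T_*$ and put
\[
X(t)=\sup_{0\le t'\le t}\big(\|\omega(t')\|_*+t'\|\omega(t')\|_{L^\infty}\big).
\]
While the solution is smooth, $X$ is finite and continuous, because $\omega$ decays exponentially by Lemma \ref{L:max}. Splitting the Biot--Savart integral at distance $r$ gives
\[
\|u\|_{L^\infty}\le C\big(r\|\omega\|_{L^\infty}+r^{-1}\|\omega\|_*\big).
\]
With $r=\sqrt t$ this yields $\|u(t)\|_{L^\infty}\le CX(t)/\sqrt t$.

For $k=0,1$, the heat semigroup satisfies
\[
\|\nabla^ke^{t\Delta}f\|_*\le Ct^{-k/2}\|f\|_*,\qquad \|\nabla^ke^{t\Delta}f\|_{L^\infty}\le Ct^{-k/2}\min\big(t^{-1}\|f\|_*,\|f\|_{L^\infty}\big).
\]
We insert these bounds in
\[
\omega(t)=e^{t\Delta}\omega(0)+\int_0^te^{(t-t')\Delta}\curl(u\times\omega)(t')\de t'.
\]
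For the $L^\infty$ norm we use the first entry of the minimum on $(0,t/2)$ and the second on $(t/2,t)$. The result is $X\le C_0c_*+C_0X^2$ with an absolute constant $C_0\ge1$. If $c_*$ is small, continuity gives $X\le2C_0c_*$ as long as the solution exists. So $u$ remains bounded, and the solution is global and smooth.
\end{proof}

\appendix
\section{}

\begin{proof}[Proof of Lemma \ref{L:weights}]
For $0<t\le T$, each of the weights satisfies
\begin{equation}\label{conv}
\int_{\R^3}(\sqrt t+|x-x'|)^{-4}m(x')\de x'\le C_T\,t^{-1/2}m(x).
\end{equation}
For $m=1$ and $m=\jb{x}^{1/2}$ this follows from $m(x')\le Cm(x)\jb{x-x'}^{1/2}$. For $m=\jb{x}^{-3}$, the region $|x-x'|\le\jb{x}/2$ contributes $Ct^{-1/2}\jb{x}^{-3}$, and its complement contributes $C\jb{x}^{-4}\log(2\jb{x})$. The general case follows by translation and superposition.

The heat kernel is bounded by $C\sqrt t(\sqrt t+|x|)^{-4}$, so $|e^{t\Delta}w_0|\le Cm$. Iterating \eqref{conv}, we find that the $k$-th term of the Neumann series is at most $C^{k+1}M^kt^{k/2}(k!)^{-1/2}m$. This proves the bound. With $m=1$, the same iteration proves uniqueness.

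For the last statement, the solutions $w_n$ are uniformly bounded. The difference $w_n-w$ solves the equation with coefficients $a_n,b_n$, datum $w_{0,n}-w_0$ and source $-\cB(a_n-a,w)-\cB(w,b_n-b)$. The datum and the source are bounded by $o(1)\jb{x}^{1/2}$, and hence so is $w_n-w$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:max}]
By Kato's inequality, $(\partial_t+u\cdot\nabla-\Delta-M)|\xi|\le m$. For large $\Lambda=\Lambda(M)$, the function $e^{\Lambda t}m$ is a supersolution of this inequality. Add to it $\alpha e^{\Lambda't}\jb{x}^N$, with $N$ larger than the growth exponent of $\xi$ and $\Lambda'$ large. Apply the maximum principle, and let $\alpha\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:flux}]
Let $\varphi_a$ be the flow of $X$, and let $a(p)\in(0,\infty]$ be the first return time of $p\in E$ to $\partial Q$. On the set $0<a<a(p)$, the map $(p,a)\mapsto\varphi_a(p)$ is injective, with Jacobian $|X\cdot\mathbf n|(p)$. Thus $\int_Ea(p)|X\cdot\mathbf n|\le|Q|$, and $a(p)$ is finite almost everywhere.

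Let $b>0$ be small, and consider the lines that end in $\Sigma$ and have $a(p)>b$. During their last $b$ units of time they sweep out a volume equal to $b$ times their flux. The swept set is contained in $\{\varphi_{-a}(p'):p'\in\Sigma,\ 0<a<b\}$. By the area formula, the latter has volume at most $b\int_\Sigma|X\cdot\mathbf n|$. Divide by $b$ and let $b\to0$.
\end{proof}

\end{document}
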